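# The character table of a typical finite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much of a typical finite group can be read from its character table. The viewpoint comes from isomorphism testing. Brooksbank, Grochow, Li, Qiao and Wilson describe a group through its low-genus quotients and the incidences between layers of a characteristic series. For almost all groups the character table is a record of the genus-1 part of this information, and we invert that record exactly. We prove the following.

- Almost no finite group is determined by its character table. For almost every $G$, exactly $|G:\Phi(G)|=|G|^{2/3+o(1)}$ isomorphism classes of groups share the table of $G$, and we list them.
- A random alternating bilinear map, of the dimensions that occur in typical groups, is determined up to a scalar by the radicals of its genus-1 quotients.
- Almost every finite group is determined by its table together with the power maps, has no outer class-preserving automorphism, and has trivial Bogomolov multiplier.

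Each statement about groups also holds for almost all groups of order $p^n$, for any fixed prime $p$.

## 1 Introduction

The character table is a classical invariant of a finite group, and it is incomplete: the dihedral and quaternion groups of order 8 have the same table. Brauer asked whether the table becomes complete when the power maps on conjugacy classes are added [Bra63], and Dade showed that it does not [Dad64]. Many families of groups with equal tables have been found since. These families are special, and they leave the quantitative problem open.

> Is a typical finite group determined by its character table? If not, how many groups share the table, and how are they related?

We answer all three questions. To our knowledge it was not known whether the proportion of groups determined by their tables tends to $0$, to $1$, or to neither.

Groups are counted up to isomorphism. A property holds for *almost all finite groups* if its proportion among groups of order at most $x$ tends to $1$ as $x\to\infty$. It holds for *almost all $p$-groups* if, with $p$ fixed, its proportion among groups of order $p^n$ tends to $1$ as $n\to\infty$.

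### 1.1 The context of this work

**First thread: groups with equal tables.** Non-isomorphic groups with the same table and power maps are called *Brauer pairs*. Eick and Müller studied them among $p$-groups [EM06]. Lewis and Wilson gave $p^{n^2/24+O(n)}$ groups of order $p^n$ with one table, for odd $p$ [LW12]. Families of that size are a vanishing proportion of the $p^{2n^3/27+o(n^3)}$ groups of order $p^n$, so they do not indicate the typical behavior.

**Second thread: typical groups.** Higman's lower bound for the number of $p$-groups comes from groups with central elementary abelian Frattini subgroup [Hig60]. Bläser, Li, Qiao and Rogovskyy sharpened the count of these groups (see [LQ26]). Recent work of Su and Xia [SX26] and of Li and Qiao [LQ26] has made it possible to describe almost all finite groups. We use the results of Su and Xia, stated below as Theorem 2.1, to pass from Higman's groups to all groups.

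**Third thread: low-genus quotients.** Brooksbank, Grochow, Li, Qiao and Wilson [BGLQW19] color the subspaces of small codimension in a layer of a group by the type of the resulting quotient of the commutator map. They then join the layers by commutator incidences. In their average-case algorithm, which builds on [LQ17], they fix some slices of a random bilinear map and use its small adjoint algebra to control the rest. We take the first idea from them. It describes what the character table records, and a small adjoint algebra also enters the last step of our reconstruction of the group from that record.

### 1.2 An outline of the twisting construction

Suppose that $W=\Phi(G)$ is central and elementary abelian, and put $V=G/W$. Commutators and $p$th powers give maps $B\colon V\times V\to W$ and $P\colon V\to W$, which determine $G$. We write $G=G(B,P)$. For $w\in V$ let $B_w$ be the linear map $v\mapsto B(v,w)$, and define the *twist*
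$$G_w=G(B,\,P+B_w).$$

**Theorem 1.** *For almost all finite groups $G$, and for almost all $p$-groups $G$, the groups with the same character table as $G$ are precisely the twists $G_w$, $w\in G/\Phi(G)$. These are pairwise non-isomorphic, so their number is exactly $|G:\Phi(G)|=|G|^{2/3+o(1)}$.*

In particular, the ratio of the number of character tables to the number of groups tends to $0$. We do not obtain an asymptotic formula for the number of tables, because the exceptional groups could contribute most of them.

### 1.3 An outline of the reconstruction

Each nonzero $\lambda\in W^*$ gives a genus-1 quotient $G/\ker\lambda$ with commutator form $\lambda B$. Let
$$R_\lambda=\{v\in V:\lambda B(v,\cdot)=0\}$$
be its radical. The table records each $R_\lambda$ and the restriction of $\lambda P$ to it.

Call a linear map $L\colon V\to W$ *inner* if $L=B_w$ for some $w$. Call it *locally inner* if $\lambda L(v)=0$ whenever $v\in R_\lambda$, or equivalently if $L(v)\in B(v,V)$ for all $v$. Inner maps are locally inner.

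**Theorem 2.** *Fix $p$, let $1.9m\le d\le 2.1m$, and let $B\colon\mathbb F_p^d\times\mathbb F_p^d\to\mathbb F_p^m$ be a uniformly random alternating bilinear map. With probability tending to $1$ as $m\to\infty$:*

1. *every locally inner map is inner;*
2. *every alternating map $B'$ with $R_\lambda(B)\subseteq R_\lambda(B')$ for all $\lambda$ is a scalar multiple of $B$.*

There are $p^{md}$ candidates for $L$ and only $m$ independent forms $\lambda B$, so testing independent forms is far too weak for a union bound. We fix half of the slices of $B$, add one further slice $X$, and test all forms in the resulting affine family at once. A high moment in $X$ shows that one slice refutes a given candidate except with probability $p^{-\Omega(m^2)}$.

### 1.4 On other local–global invariants

Burnside found the first groups with outer automorphisms that preserve every conjugacy class [Bur13]. The *Bogomolov multiplier* $B_0(G)$ consists of the classes in $H^2(G,\mathbb C^\times)$ that vanish on every abelian subgroup. It is an obstruction in Noether's rationality problem [Bog87]. Jezernik and Sánchez showed that it is nontrivial for a logarithmically generic set of $p$-groups [JS21]. On the ordinary scale the opposite holds.

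**Theorem 3.** *Almost all finite groups $G$, and almost all $p$-groups $G$, have the following properties.*

1. *$G$ belongs to no Brauer pair.*
2. *Every class-preserving automorphism of $G$ is inner.*
3. *$B_0(G)=0$.*

**Structure of the paper.** Section 2 contains preliminaries. Section 3 compares character tables, and Section 4 relates random bilinear maps to typical groups. Theorem 2 is proved in Section 5, and Theorems 1 and 3 in Section 6.

## 2 Preliminaries

**Notation.** The prime $p$ is fixed and $\zeta=e^{2\pi i/p}$. We put $V=\mathbb F_p^d$, $W=\mathbb F_p^m$, $n=d+m$ and $\Gamma=\mathrm{GL}(V)\times\mathrm{GL}(W)$. The image in $V$ of a group element $g$ is $\bar g$. For $v\in V$ put
$$\Lambda_v=\{\lambda\in W^*:v\in R_\lambda\}.$$

**Groups from bilinear maps.** A *datum* is a pair $(B,P)$ in which $B\colon V\times V\to W$ is alternating and bilinear. For odd $p$, the map $P\colon V\to W$ is linear. For $p=2$, it is a quadratic map with $P(v+w)=P(v)+P(w)+B(v,w)$.

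The data form a vector space $\mathcal D$ of dimension $m\binom{d+1}2$. If $(B,P)$ is uniform in $\mathcal D$, then $B$ is a uniform alternating map. For fixed $B$, the possible maps $P$ form a coset of $\mathrm{Hom}(V,W)$.

We use the standard classification of central extensions of $V$ by $W$ (cf. [Hig60]). Up to equivalence they correspond bijectively to data, through $B(\bar g,\bar h)=[g,h]$ and $P(\bar g)=g^p$. We have $\Phi(G(B,P))=W$ exactly when the values of $B$ and $P$ span $W$. Two such spanning data give isomorphic groups exactly when they lie in one orbit of $\Gamma$, acting by
$$(g,h)\cdot(B,P)=\bigl(hB(g^{-1}\cdot,g^{-1}\cdot),\ hPg^{-1}\bigr).$$
For odd $p$ and a scalar $c\ne0$, this gives
$$(c,c^2)\cdot(B,P)=(B,cP),\qquad (c,c)\cdot(cB,P)=(B,P). \tag{2.1}$$

**Theorem 2.1** (Su–Xia [SX26]). *For fixed $p$, almost all groups of order $p^n$ have central elementary abelian Frattini subgroup. Almost all groups of order at most $x$ have order $2^{\lfloor\log_2x\rfloor}$.*

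**Characters.** Two groups have *the same character table* if there are bijections between their irreducible characters and between their conjugacy classes that preserve all character values. Such bijections preserve degrees and class sizes.

An irreducible character $\chi$ of $G(B,P)$ *lies over* the unique $\lambda\in W^*$ with $\chi(z)=\chi(1)\zeta^{\lambda(z)}$ for all $z\in W$. Then
$$\chi(g)=0\ \text{ if }\bar g\notin R_\lambda,\qquad \bigl(\chi(g)/\chi(1)\bigr)^p=\zeta^{\lambda P(\bar g)}\ \text{ if }\bar g\in R_\lambda. \tag{2.2}$$
In the first case $g$ is conjugate to some $gz$ with $z\in W$ and $\lambda(z)\neq0$. In the second, $g$ is central modulo $\ker\lambda$, so it acts as a scalar by Schur's lemma.

## 3 Groups with a common character table

### 3.1 What the table records

**Lemma 3.1.** *Let $G=G(B,P)$ satisfy $Z(G)=G'=W$, and let $H$ have the same character table. Then $H\cong G(B',P')$ for a datum such that, for every $\lambda\in W^*$,*
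$$R_\lambda(B')=R_\lambda(B)\qquad\text{and}\qquad \lambda P'=\lambda P\ \text{ on }R_\lambda(B).$$
*If the bijection of classes commutes with $p$th powers, we may also take $P'=P$.*

*Proof.* The central elements are the classes of size 1. The map $z\mapsto(\chi(z)/\chi(1))_\chi$ is an injective homomorphism on the center. So the bijection of classes restricts to an isomorphism $Z(G)\to Z(H)$, and we identify both groups with $W$.

The map $g\mapsto(\chi(g))_{\chi(1)=1}$ is a homomorphism with kernel $G'$, and its image can be read from the table. This identifies $H/H'$ with $V$, compatibly with the bijection of classes. It also shows that the classes in $H'$ correspond to those in $G'$, so $H'=Z(H)=W$.

Hence $H$ is a central extension of $V$ by $W$, with some datum $(B',P')$. Corresponding characters lie over the same $\lambda$. By (2.2), any character over $\lambda$ determines $R_\lambda$ and the restriction of $\lambda P$ to $R_\lambda$. The last assertion follows from $P(\bar g)=g^p$. ∎

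### 3.2 Twisting the power map

Call a line $\langle v\rangle\le V$ *heavy* if $\dim\Lambda_v\ge2$. Say that $B$ is *separated* if $\Lambda_v\cap\Lambda_{v'}=0$ for any two distinct heavy lines $\langle v\rangle$ and $\langle v'\rangle$.

**Proposition 3.2.** *If $B$ is separated and $L$ is locally inner, then $G(B,P)$ and $G(B,P+L)$ have the same character table.*

*Proof.* Let $G=G(B,P)$ and $\tilde V=(\mathbb Z/p^2)^d$, with reduction map $x\mapsto\bar x\in V$. Form the fiber product and its central subgroup
$$\hat G=\{(g,x)\in G\times\tilde V:\bar g=\bar x\},\qquad N=\{(-L(\bar x),\,px):x\in\tilde V\}.$$
Then $H=\hat G/N$ is a central extension of $V$ by $W$ with commutator map $B$. Since
$$(g,x)^p=(P(\bar x),px)\equiv(P(\bar x)+L(\bar x),0)\pmod N,$$
we have $H\cong G(B,P+L)$.

*The characters.* For each $\lambda\in W^*$ choose a linear character $\nu_\lambda$ of $\tilde V$ with $\nu_\lambda(px)=\zeta^{\lambda L(\bar x)}$. We specify the choice below. For $\chi\in\mathrm{Irr}(G)$ over $\lambda$, define
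$$\chi^*(g,x)=\chi(g)\,\nu_\lambda(x).$$
This is an irreducible character of $\hat G$ with $N$ in its kernel, so it belongs to $\mathrm{Irr}(H)$. It lies over $\lambda$, and so $\chi$ can be recovered from it. The map $\chi\mapsto\chi^*$ is thus injective and preserves degrees. As $|G|=|H|$, it is a bijection.

*The choice of $\nu_\lambda$.* Pick a generator $v$ of each line of $V$ and a lift $x_v\in\tilde V$. Set $x_{jv}=jx_v$ for $0\le j<p$. Because $L$ is locally inner, $\nu_\lambda(x_v)^p=1$ whenever $\lambda\in\Lambda_v$.

Next pick a generator $\lambda$ of each line of $W^*$, and choose $\nu_\lambda$. By separation, $\lambda$ lies in $\Lambda_v$ for at most one heavy line $\langle v\rangle$. If there is such a line, multiply $\nu_\lambda$ by a character of $V$ to arrange $\nu_\lambda(x_v)=1$. This does not change $\nu_\lambda$ on $p\tilde V$. Finally put $\nu_{j\lambda}=\nu_\lambda^j$ for $0\le j<p$.

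Now for every $v\in V$ the function $\lambda\mapsto\nu_\lambda(x_v)$ is a homomorphism on $\Lambda_v$. It is trivial if $v=0$ or $\langle v\rangle$ is heavy. Otherwise $\dim\Lambda_v\le1$, and the claim follows from $\nu_{j\lambda}=\nu_\lambda^j$. So there is $z_v\in W$ with
$$\zeta^{\lambda(z_v)}\nu_\lambda(x_v)=1\qquad\text{for all }\lambda\in\Lambda_v.$$

*The classes.* Define a bijection $\theta\colon G\to H$ by $\theta(g)=(gz_v,x_v)N$, where $v=\bar g$. For $\chi$ over $\lambda$,
$$\chi^*(\theta(g))=\chi(g)\,\zeta^{\lambda(z_v)}\nu_\lambda(x_v).$$
If $\lambda\in\Lambda_v$, the right side is $\chi(g)$. If not, $\chi(g)=0$ by (2.2), and the same conclusion holds. Since characters separate classes, $\theta$ induces the required bijection of classes. ∎

### 3.3 The construction through an example

Let $p=2$, $d=2$, $m=1$ and $P(x,y)=xy$, so that $G$ is dihedral of order 8. The four twists have power maps
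$$xy,\qquad xy+x,\qquad xy+y,\qquad xy+x+y.$$
The first three give the dihedral group and the last gives the quaternion group. Here the symmetries of $B$ identify three of the twists. A typical $B$ has no such symmetries, as we show next.

## 4 A random model of groups

In Sections 4 and 5, and in the probabilistic statements of Section 6, we assume $1.9m\le d\le2.1m$. All asymptotic statements are uniform in this range as $n\to\infty$. A *random datum* is a uniform element of $\mathcal D$.

### 4.1 Generic conditions

The fixed-point estimates below are of a standard kind; compare [HM07]. We include them in the form we need.

**Lemma 4.1.** *With probability $1-o(1)$, a random datum satisfies the following.*

- **(G1)** *The values of $B$ span $W$, and $B_w\ne0$ for $w\neq0$. Hence $Z(G)=G'=\Phi(G)=W$.*
- **(G2)** *$B$ is separated.*
- **(G3)** *The only elements of $\Gamma$ fixing $B$ are the scalar pairs $(c,c^2)$. The only linear maps $M$ with $B(Mv,u)=B(v,Mu)$ for all $u,v$ are scalars.*
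- **(G4)** *If $p$ is odd, $P$ is not inner.*

*Moreover, the expected number of nonidentity elements of $\Gamma$ fixing $(B,P)$ is $o(1)$.*

*Proof.* Condition (G1) fails with probability at most $p^{m-\binom d2}+p^{d-m(d-1)}$. Condition (G4) fails with probability at most $p^{d-md}$.

For (G2), recall that linearly independent $\lambda$ give independent uniform forms $\lambda B$. A given nonzero vector lies in the radical of such a form with probability $p^{-(d-1)}$. A given plane does so with probability $p^{-(2d-3)}$.

A failure of (G2) gives independent vectors $v,v'$, a nonzero $\lambda\in\Lambda_v\cap\Lambda_{v'}$, and functionals $\lambda_1\in\Lambda_v\setminus\langle\lambda\rangle$ and $\lambda_2\in\Lambda_{v'}\setminus\langle\lambda\rangle$. The expected number of these with $\lambda,\lambda_1,\lambda_2$ independent is at most
$$p^{2d+3m-(2d-3)-2(d-1)}=p^{3m-2d+5}=o(1).$$
If they are dependent, then $\lambda$ and $\lambda_1$ both lie in $\Lambda_v\cap\Lambda_{v'}$. This has probability at most $p^{2d+2m-2(2d-3)}=o(1)$.

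For (G3), let $g$ be a linear map of $V$. Let $t=t(g)\le\lfloor d/20\rfloor$ be maximal such that there are vectors $v_1,\dots,v_t$ with $v_1,gv_1,\dots,v_t,gv_t$ linearly independent. Let $S$ be the span of these $2t$ vectors, and let $Y$ be a complement of $S$.

If $t<\lfloor d/20\rfloor$, maximality gives $gy\in S+\langle y\rangle$ for every $y\in Y$. Then there is a scalar $c$ with $(g-c)Y\subseteq S$, and so $\operatorname{rank}(g-c)\le4t$. Thus $t=0$ only for scalars. For large $d$ and each $t\ge1$, at most $p^{21td}$ maps have $t(g)=t$; for $t=\lfloor d/20\rfloor$ this follows from $d^2\le 21td$.

Put $Y_0=Y\cap g^{-1}Y$. Then $\dim Y_0\ge d-4t\ge1.5m$. If $(g,h)\in\Gamma$ fixes $B$, then
$$B(gv_i,gu)=hB(v_i,u)\qquad(1\le i\le t,\ u\in Y_0).$$
These equations prescribe $B$ on $\langle gv_1,\dots,gv_t\rangle\times gY_0$ in terms of its values on $\langle v_1,\dots,v_t\rangle\times Y$. The two sets of values are independent, so the equations hold with probability at most $p^{-1.5tm^2}$. The same bound applies to the equations $B(gv_i,u)=B(v_i,gu)$ for $u\in Y_0$.

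Summing over non-scalar $g$, and over $h$ in the first case, gives at most
$$\sum_{t\ge1}p^{21td+m^2-1.5tm^2}=o(1).$$
If $g=c$ is a scalar and $\operatorname{rank}(h-c^2)=r\ge1$, then $(g,h)$ fixes $B$ with probability $p^{-r\binom d2}$. There are at most $p^{2rm+1}$ such pairs, so they also contribute $o(1)$. This proves (G3).

Finally, by (2.1), a pair $(c,c^2)$ with $c\ne1$ fixes $(B,P)$ only if $P=0$. This has probability $p^{-md}$, and the last assertion follows. ∎

### 4.2 From random data to typical groups

**Proposition 4.2.** *Suppose an isomorphism-invariant property holds for $G(B,P)$ with probability $1-o(1)$, for each fixed $p$. Then it holds for almost all $p$-groups and almost all finite groups. Also, $|G:\Phi(G)|=|G|^{2/3+o(1)}$ for almost all of these groups.*

*Proof.* By Theorem 2.1 it suffices to consider groups of order $p^n$ that come from spanning data. For given $d$ their number is at most
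$$|\mathcal D|=p^{md^2/2+O(n^2)},$$
and their total number is at least $p^{2n^3/27-O(n^2)}$ [Hig60]. Subject to $d+m=n$, the function $md^2/2$ has its unique maximum $2n^3/27$ at $d=2m$. So for every fixed $\varepsilon>0$, the groups with $|d/n-2/3|>\varepsilon$ are negligible. This proves the last assertion, and it lets us assume $1.9m\le d\le2.1m$.

Fix such a $d$, and let $\mathcal E\subseteq\mathcal D$ be the set of data for which the property fails. The number of orbits of $\Gamma$ in $\mathcal E$ is
$$\frac1{|\Gamma|}\sum_{x\in\mathcal E}|\Gamma_x|\ \le\ \frac1{|\Gamma|}\Bigl(|\mathcal E|+\sum_{\gamma\ne1}|\mathrm{Fix}_{\mathcal D}(\gamma)|\Bigr)=o\!\left(\frac{|\mathcal D|}{|\Gamma|}\right),$$
by Lemma 4.1. By (G1), the number of orbits of spanning data is at least $(1-o(1))|\mathcal D|/|\Gamma|$. ∎

## 5 Reconstruction from genus-1 quotients

### 5.1 Adding one slice

Let $U$ be an $\mathbb F_p$-space of dimension $a$, and let $A\colon V\times V\to U$ be alternating. Call a linear map $\ell\colon V\to U$ *reduced* if
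$$\operatorname{rank}\ell\le\operatorname{rank}(\ell+A_u)\qquad\text{for all }u\in V.$$
For an alternating form $X$ on $V$ and $\alpha\in V^*$, put
$$Y_X(\ell,\alpha)=\sum_{\mu\in U^*}\ \sum_{0\ne v\in\operatorname{rad}(X+\mu A)}\zeta^{\alpha(v)+\mu\ell(v)},$$
$$T(\ell,\alpha)=p^{a-d+1}\sum_{0\neq v\in\ker\ell}\zeta^{\alpha(v)}.$$

**Lemma 5.1.** *Let $\rho$ be sufficiently large. Suppose that $\operatorname{rank}A_u\ge2\rho$ for all $u\ne0$, and that $\ell$ is reduced. For each $\alpha$, a uniformly random $X$ satisfies*
$$|Y_X(\ell,\alpha)-T(\ell,\alpha)|\le p^{a-\rho/4}$$
*with probability at least $1-p^{-\rho^2/20}$.*

*Proof.* For $u\neq0$ we have
$$2\rho\le\operatorname{rank}A_u\le\operatorname{rank}(A_u+\ell)+\operatorname{rank}\ell\le2\operatorname{rank}(A_u+\ell).$$
Hence
$$\operatorname{rank}(A_u+\ell)\ge\rho\qquad(u\ne0). \tag{5.1}$$

The indicator of $v\in\operatorname{rad}(X+\mu A)$ is $p^{-d}\sum_w\zeta^{X(v,w)+\mu A(v,w)}$. Substituting this and summing over $\mu$ gives
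$$Y_X(\ell,\alpha)=p^{a-d}\sum_{\substack{v\ne0,\ w\in V\\A(v,w)+\ell(v)=0}}\zeta^{X(v,w)+\alpha(v)}.$$
The terms with $w\in\langle v\rangle$ add up to $T(\ell,\alpha)$. So the error is
$$E=p^{a-d}\sum_{(v,w)\in S}\zeta^{X(v,w)+\alpha(v)},$$
where $S$ is the set of linearly independent pairs with $A(v,w)+\ell(v)=0$.

Let $k\ge2$ be even. Put $\epsilon_i=1$ for $i\le k/2$ and $\epsilon_i=-1$ otherwise. Expanding $|E|^k$ and averaging over $X$ gives
$$\mathbb E|E|^k\le p^{k(a-d)}\,\#\Bigl\{(v_i,w_i)_{i\le k}\in S^k:\ \sum_i\epsilon_i\,v_i\wedge w_i=0\Bigr\}. \tag{5.2}$$

For a tuple counted in (5.2), consider the map $V^*\to\mathbb F_p^{2k}$ given by $\xi\mapsto(\xi(v_i),\xi(w_i))_i$. Its image is totally isotropic for the nondegenerate form $\sum_i\epsilon_i(x_iy_i'-y_ix_i')$. So its rank is at most $k$. That is, the $2k$ vectors $v_i,w_i$ span a space of dimension at most $k$.

We count such tuples one pair at a time. Let $F$ be the span of the earlier pairs, so that $|F|\le p^k$. Suppose the next pair $(v,w)\in S$ increases the dimension by $e$.

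- If $e=0$, there are at most $p^{2k}$ choices.
- If $e=2$, choose $v\neq0$. Then $w$ satisfies an affine system of rank at least $2\rho$. There are at most $p^{2(d-\rho)}$ choices.
- If $e=1$ and $v\in F$, the same argument gives at most $p^{k+d-2\rho}$ choices.
- If $e=1$ and $v\notin F$, then $w=cv+u$ for a scalar $c$ and some $u\in F$. Here $u\ne0$, because $v$ and $w$ are independent. The defining equation of $S$ says that $v\in\ker(A_u+\ell)$. By (5.1) there are at most $p^{k+1+d-\rho}$ choices.

For each $e$, the total is at most $p^{2k+e(d-\rho)}$. The increments sum to at most $k$, and there are at most $3^k$ sequences of increments. So the count in (5.2) is at most $3^kp^{2k^2+k(d-\rho)}$, and
$$\mathbb E|E|^k\le\bigl(3p^{a-\rho+2k}\bigr)^k.$$
Take $k=2\lfloor\rho/8\rfloor$, so that $2k\le\rho/2$. For large $\rho$, Markov's inequality gives
$$\Pr\bigl[|E|>p^{a-\rho/4}\bigr]\le(3p^{-\rho/4})^k\le p^{-\rho^2/20}.\qquad∎$$

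### 5.2 Proof of Theorem 2

Put $a=\lfloor m/2\rfloor$ and $J=m-a$. Write $W=U\oplus\mathbb F_p^J$ with $\dim U=a$, and correspondingly $B=(A,X_1,\dots,X_J)$. These components are independent and uniform.

If $\operatorname{rank}A_u\le a-2$ for some $u\ne0$, then two independent functionals $\mu\in U^*$ satisfy $\mu A_u=0$. This has probability at most $p^{d+2a-2(d-1)}=o(1)$. So we may fix $A$ satisfying the hypothesis of Lemma 5.1 with $\rho=(a-1)/2$.

For a reduced map $\ell$, let $\mathcal A_j(\ell)$ be the event that the estimate of Lemma 5.1 holds with $X=X_j$ for all $\alpha\in V^*$. It fails with probability at most $\eta=p^{d-\rho^2/20}$. For fixed $\ell$ these $J$ events are independent.

There are at most $p^{ad}$ reduced maps, and $0$ is one of them. Both $J\eta$ and $p^{ad}\eta^J$ tend to $0$. So with probability $1-o(1)$:

- **(a)** $\mathcal A_j(0)$ holds for every $j$;
- **(b)** for every reduced $\ell$, the event $\mathcal A_j(\ell)$ holds for some $j$.

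By (a), for every $j$ we have
$$Y_{X_j}(0,0)=(1+o(1))\,p^{a+1}. \tag{5.3}$$

Now let $L=(\ell,\alpha_1,\dots,\alpha_J)$ be locally inner. After adding an inner map, we may assume that $\ell$ is reduced. We must show that $L=0$.

The form $X_j+\mu A$ equals $\lambda B$ for a functional $\lambda$ with $\lambda L=\alpha_j+\mu\ell$. Since $L$ is locally inner, every summand of $Y_{X_j}(\ell,\alpha_j)$ equals $1$. Therefore
$$Y_{X_j}(\ell,\alpha_j)=Y_{X_j}(0,0)\qquad\text{for every }j. \tag{5.4}$$

Suppose that $\ell\ne0$. Then $|\ker\ell|\le p^{d-1}$, so $|T(\ell,\alpha)|\le p^a$ for all $\alpha$. For the index $j$ given by (b), we get $|Y_{X_j}(\ell,\alpha_j)|\le(1+o(1))p^a$. This contradicts (5.3) and (5.4). Hence $\ell=0$.

Suppose next that $\alpha_j\ne0$ for some $j$. Then $T(0,\alpha_j)=-p^{a-d+1}$, and (a) gives $|Y_{X_j}(0,\alpha_j)|=o(p^a)$. This is again a contradiction. So $L=0$, which proves part 1.

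For part 2, assume also (G1) and (G3). For each $u$, the map $B'(\cdot,u)$ is locally inner with respect to $B$. By part 1 it equals $B_{Mu}$ for some vector $Mu$. This vector is unique by (G1), so $M$ is linear. Since $B$ and $B'$ are alternating,
$$B(v,Mu)=B'(v,u)=-B'(u,v)=-B(u,Mv)=B(Mv,u).$$
By (G3), $M$ is a scalar. ∎

## 6 On the invariants of a typical group

By Proposition 4.2 it suffices to treat a random datum. We assume (G1)–(G4) and the conclusions of Theorem 2, and put $G=G(B,P)$.

### 6.1 Proof of Theorem 1

Every twist $G_w$ has the character table of $G$, by (G2) and Proposition 3.2.

Conversely, let $H$ have this table, and write $H\cong G(B',P')$ as in Lemma 3.1. Theorem 2(2) gives $B'=cB$, and $c\neq0$ because $H$ is nonabelian. If $p=2$ then $c=1$. If $p$ is odd, (2.1) lets us replace $B'$ by $B$ without changing $P'$. Now $P'-P$ is linear, and it is locally inner by Lemma 3.1. By Theorem 2(1) it equals some $B_w$. Thus $H\cong G_w$.

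Finally, suppose that $G_w\cong G_{w'}$. Some element of $\Gamma$ then fixes $B$ and carries $P+B_w$ to $P+B_{w'}$. By (G3) it has the form $(c,c^2)$.

If $c\ne1$, then $p$ is odd and (2.1) gives $(c-1)P=B_{w'-cw}$, contrary to (G4). So $c=1$, and $w=w'$ by (G1). There are therefore exactly $p^d=|G:\Phi(G)|$ groups with the table of $G$. Proposition 4.2 gives the estimate $|G|^{2/3+o(1)}$. ∎

**Remark 6.1.** Adding the Frobenius–Schur indicators to the table still does not determine a typical finite group. For $p=2$, a character $\chi$ over $\lambda$ has indicator
$$\chi(1)\,2^{-d}\sum_v(-1)^{\lambda P(v)}.$$
We have $P(v)+B_w(v)=P(v+w)+P(w)$. So the bijection $\chi\mapsto\chi^*$ for the twist $G_w$ preserves all indicators whenever $P(w)=0$. The values $P(w)$, $w\ne0$, are uniform and pairwise independent. By Chebyshev's inequality, with probability $1-o(1)$ there are $(1+o(1))2^{d-m}$ such $w$.

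### 6.2 Proof of Theorem 3

For part 1, suppose that $H$ has the table and power maps of $G$. Lemma 3.1 allows us to take $P'=P$. As above we may take $B'=B$, so $H\cong G$.

For part 2, a class-preserving automorphism acts trivially on $W$ and on $V$. It therefore has the form $g\mapsto gL(\bar g)$ for a linear map $L\colon V\to W$. Preservation of classes says that $L(v)\in B(v,V)$ for all $v$. By Theorem 2(1), $L=B_w$ for some $w$. The automorphism is then conjugation by a preimage of $w$.

Part 3 needs one more estimate.

**Lemma 6.2.** *With probability $1-o(1)$, every alternating form $X$ on $V$ that vanishes on all pairs $(v,w)$ with $B(v,w)=0$ equals $\lambda B$ for some $\lambda\in W^*$.*

*Proof.* Call a form *small* if its rank is at most $0.55d$. A uniform alternating form has a radical of dimension at least $c$ with probability $O(p^{-\binom c2})$, by a union bound over $c$-dimensional subspaces. So for large $d$ it is small with probability at most $p^{-0.1d^2}$.

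Two further union bounds show that, with probability $1-o(1)$:

- no form $\lambda B$ with $\lambda\ne0$ is small;
- for no $X$ are there six linearly independent $\lambda$ with $X+\lambda B$ small.

The second statement fails with probability at most $p^{d^2/2+6m-0.6d^2}$. It implies that each coset $X+W^*B$ contains at most $p^5$ small forms.

Orthogonality of characters gives
$$p^{m-2d}\sum_{B(v,w)=0}\zeta^{X(v,w)}=\sum_{\lambda\in W^*}p^{-\operatorname{rank}(X+\lambda B)}. \tag{6.1}$$
If $X$ vanishes on all pairs with $B(v,w)=0$, the left side is the same as for $X=0$. It is therefore at least $1$.

Suppose that $X\notin W^*B$. Then every form $X+\lambda B$ has rank at least $2$. At most one of them has rank below $d/4$, since the difference of two such forms would be small. So the right side of (6.1) is at most
$$p^{-2}+p^{5-d/4}+p^{m-0.55d}<1$$
for large $d$. This is a contradiction. ∎

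Now let $1\to\mathbb C^\times\to\tilde G\to G\to1$ be a central extension representing a class in $B_0(G)$. Commuting elements of $G$ lift to commuting elements of $\tilde G$. In particular, the preimage $Z$ of $W$ is central in $\tilde G$. Since $\mathbb C^\times$ is divisible, we can write $Z=\mathbb C^\times\times W$.

Commutation in $\tilde G$ is then an alternating biadditive map $V\times V\to Z$. It has the form $(\zeta^X,B)$, where $X$ is an alternating form that vanishes whenever $B$ does. By Lemma 6.2, $X=\lambda B$ for some $\lambda$. Hence
$$[\tilde G,\tilde G]=\{(\zeta^{\lambda(z)},z):z\in W\},$$
and this subgroup meets $\mathbb C^\times$ trivially. So $\mathbb C^\times$ embeds in the abelianization of $\tilde G$. By divisibility, its identity map extends to a homomorphism $\tilde G\to\mathbb C^\times$. The extension splits, and therefore $B_0(G)=0$. ∎
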